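\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{claim}{Claim}[section]

\newcommand{\dist}{\mathsf{dist}}
\newcommand{\rt}{\mathsf{rt}}
\newcommand{\wts}{\omega}
\newcommand{\brac}[1]{\left(#1\right)}

\begin{document}

\title{Breaking the $n^{3/2}$ Barrier for\\ Replacement Path Preservers and Distance Preservers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a weighted directed graph on $n$ vertices and two terminals $s,t$, we ask how many edges must be kept so that a shortest path from $s$ to $t$ survives the failure of any one edge.

Bodwin, Grandoni, Parter and Vassilevska Williams [ICALP 2017] showed that the answer is the worst-case size of a distance preserver for $n$ pairs of vertices. For $p$ pairs, Coppersmith and Elkin [SODA 2005] proved an upper bound of $O(n\sqrt p)$ and a lower bound of $\Omega(n^{2/3}p^{2/3})$. For $p\ge n$ these exponents had not been improved in weighted graphs, even undirected or acyclic ones.

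We improve the upper bound by a polynomial factor. With arbitrary real weights, any $p$ distances are preserved by $\tilde O(n^{20/21}p^{11/21}+n)$ edges in directed graphs, by $O(n^{8/9}p^{5/9}+n)$ edges in undirected graphs, and by $O(n^{4/5}p^{3/5}+n)$ edges in acyclic graphs. In particular, all replacement path distances of a weighted digraph are preserved by a subgraph with $\tilde O(n^{3/2-1/42})$ edges.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}
Let $G=(V,E,\wts)$ be a weighted digraph on $n$ vertices, and let $s,t\in V$. A replacement path is a shortest path from $s$ to $t$ after some edges have failed. The time needed to compute such paths has been studied for one failure \cite{RZ12}, for two failures \cite{VWX22,CZ24,NV26,HT26a}, and for any constant number of failures \cite{HT26b}. Behind these algorithms lies a structural question: how much of the graph do the replacement paths need? A subgraph that retains all replacement path distances is called a \emph{fault-tolerant preserver}. In unweighted graphs, the known sizes of single-source preservers \cite{PP13,Par15} were taken in \cite{VWX22} as evidence that two failures admit a subcubic combinatorial algorithm, which Chechik and Zhang \cite{CZ24} then found.

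For weighted graphs, Bodwin, Grandoni, Parter and Vassilevska Williams \cite{BGPV17} settled the question in all cases but one. With two failures, $\Omega(n^2)$ edges can be necessary. With one failure in an undirected graph, $O(n)$ edges suffice. For one failure in a digraph, they showed that the answer lies between $\Omega(n^{4/3})$ and $O(n^{3/2})$, and that determining it is the same as solving the distance preserver problem for $n$ pairs.

A \emph{distance preserver} for a set of $p$ vertex pairs is a subgraph in which each of the pairs has the same distance as in $G$. Coppersmith and Elkin \cite{CE06} proved that $O(n\sqrt p)$ edges always suffice, and that weighted graphs can require $\Omega(n^{2/3}p^{2/3})$ edges. Better upper bounds are known for few pairs: $O(n+n^{1/2}p)$ in undirected graphs \cite{CE06}, and $O(n+n^{2/3}p)$ in digraphs \cite{Bod21}. All three upper bounds use only \emph{consistency}: two unique shortest paths that both go from $u$ to $v$ agree between $u$ and $v$. The lines of a finite plane are consistent and have $\Theta(n^{3/2})$ edges, so this property alone cannot give more; see \cite{BHT23}. To the best of our knowledge, no polynomial improvement over $O(n\sqrt p)$ was known for weighted graphs at any $p\ge n$.

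\subsection{Our results}
Our main result is such an improvement. The weights are arbitrary reals, with no negative cycle in the directed case and no negative edge in the undirected case. The notation $\tilde O$ hides a power of $\log n$ only.

\begin{theorem}\label{preserver}
Given a weighted graph $G$ on $n$ vertices and $p$ pairs of vertices, there is a distance preserver whose number of edges is:
\begin{enumerate}[(1),leftmargin=*]
\item $\tilde O(n^{20/21}p^{11/21}+n)$, if $G$ is directed;
\item $O(n^{8/9}p^{5/9}+n)$, if $G$ is undirected;
\item $O(n^{4/5}p^{3/5}+n)$, if $G$ is directed and acyclic.
\end{enumerate}
\end{theorem}

All three bounds are polynomially smaller than $n\sqrt p$ whenever $n^{\epsilon}\le p\le n^{2-\epsilon}$. They also beat the bounds for few pairs once $p$ exceeds $n^{3/5}$, $n^{7/8}$ and $n^{3/4}$, respectively. At $p=n$, the old bound $n^{3/2}$ becomes $\tilde O(n^{31/21})$, $O(n^{13/9})$ and $O(n^{7/5})$. The preserver is the obvious one: perturb the weights so that shortest paths are unique, and take the union of the $p$ paths. What is new is the bound on its size.

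For replacement paths we obtain the following.

\begin{theorem}\label{replacement}
Given a weighted digraph $G=(V,E,\wts)$ on $n$ vertices without negative cycles, and vertices $s,t\in V$, there is a subgraph $H$ with $\tilde O(n^{3/2-1/42})$ edges such that $\dist(s,t,H\setminus\{f\})=\dist(s,t,G\setminus\{f\})$ for every $f\in E$.
\end{theorem}

These bounds do not meet the lower bound $\Omega(n^{2/3}p^{2/3})$, and the exact exponent remains open.

\subsection{Other related works}
Stronger bounds are known without weights: $O(n^{2/3}p^{2/3}+np^{1/3})$ for undirected graphs \cite{BV16}, and $\tilde O(n^{5/6}p^{2/3}+n)$ for digraphs \cite{HXX25}. The second of these is still $n^{3/2}$ at $p=n$. The paper \cite{HXX25} also reduces directed preservers to undirected ones, with a loss that does not allow a bound below $n^{3/2}$ at $p=n$. Fast constructions of directed preservers are studied in \cite{BDH26}.

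The work closest to our method is that of Bodwin \cite{Bod19}, who characterized the systems of paths that can be unique shortest paths by an infinite family of forbidden rerouting patterns. We use one simple obstruction of this kind, and show that dense systems cannot avoid it. Our count of this obstruction is modeled on Sz\'ekely's proof of the Szemer\'edi--Trotter theorem \cite{Sze97}. Bodwin, Hoppenworth and Trabelsi \cite{BHT23} related preservers to extremal path systems, and our first step, which makes the paths edge-disjoint, is in the spirit of their reductions.

\subsection{Sparser preservers for acyclic graphs}
To see the idea, suppose that $G$ has $\ell$ layers of $h=n/\ell$ vertices, and consists of $p$ edge-disjoint unique shortest paths, each crossing all layers. Consistency gives $p\le h^2$, which is the old bound $\ell p\le n\sqrt p$.

If $p$ is close to $h^2$, then there are $\Omega(p^4/h^4)$ four-cycles between any two consecutive layers. A four-cycle consists of two pairs of opposite edges. Take the heavier pair. The two paths that use it could trade places at this layer without increasing their total length, and we call this a \emph{swap}. One swap is harmless, because after it the paths end at the wrong terminals. But two swaps between the same two paths restore the terminals, and this contradicts uniqueness; see Figure~\ref{double}. Hence $\ell\cdot p^4/h^4=O(p^2)$, which rearranges to $\ell p=O(n^{4/5}p^{3/5})$. In an acyclic graph, dyadic intervals of a topological order take the place of the layers.

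\begin{figure}[ht]
\centering
\begin{tikzpicture}[thick,scale=0.9,dot/.style={circle,fill,inner sep=1.7pt}]
\node[dot,label=90:{$a$}] (a) at (0,1.5) {};
\node[dot,label=90:{$b$}] (b) at (2,1.5) {};
\node[dot,label=90:{$u$}] (u) at (6,1.5) {};
\node[dot,label=90:{$v$}] (v) at (8,1.5) {};
\node[dot,label=-90:{$a'$}] (a2) at (0,0) {};
\node[dot,label=-90:{$b'$}] (b2) at (2,0) {};
\node[dot,label=-90:{$u'$}] (u2) at (6,0) {};
\node[dot,label=-90:{$v'$}] (v2) at (8,0) {};
\node at (-1,1.5) {$x$};
\node at (-1,0) {$z$};
\draw[->] (a)--(b); \draw[->,dashed] (b)--(u); \draw[->] (u)--(v);
\draw[->] (a2)--(b2); \draw[->,dashed] (b2)--(u2); \draw[->] (u2)--(v2);
\draw[->,orange] (a)--(b2); \draw[->,orange] (a2)--(b);
\draw[->,orange] (u)--(v2); \draw[->,orange] (u2)--(v);
\end{tikzpicture}
\caption{If both orange pairs are no heavier than the black pairs they replace, then $x$ and $z$ can exchange their dashed parts at no extra cost.}
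\label{double}
\end{figure}

\subsection{Sparser preservers for general graphs}
A general graph has no topological order, and two paths may pass their swaps in opposite orders. So we have to find an order that many paths follow. We cut each path into $k$ windows, and compare the length of a window with the roundtrip distances between its vertices.

If the roundtrip distances are larger, then the windows can be made acyclic by deleting few edges. This follows from Seymour's theorem on feedback arc sets \cite{Sey95}. Each path then breaks into about $k$ increasing pieces, and the count above loses only a power of $k$. Otherwise, some ball of small roundtrip radius contains many vertices. Many paths pass through this ball, and they are increasing, at the scale of a window, in the distance from its center. The count then applies to these paths with about $k$ layers. Balancing the two cases gives the bound for digraphs. In undirected graphs the first case never occurs.

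\subsection{Organization}
Section~\ref{prelim} introduces line systems. Section~\ref{ordered} bounds the size of systems that follow a common order, and Section~\ref{finding} shows how to find such an order. Section~\ref{final} proves the two theorems.

\section{Preliminaries}\label{prelim}
Logarithms have base $2$, and $n\ge 2$. We write $\dist(u,v,G)$ for the distance from $u$ to $v$ in $G$, and $\pi[u,v]$ for the sub-path of a path $\pi$ from $u$ to $v$. Pairs with infinite distance are ignored, and we assume $1\le p\le n^2$.

\subsection{Line systems}
\begin{definition}
A \emph{line system} consists of a finite set $V$ of vertices, a function $D:V\times V\to\mathbb R_{\ge0}$, and a family of sequences of distinct vertices, called \emph{lines}. The function $D$ obeys the triangle inequality, and $D(u,v)=0$ if and only if $u=v$. The lines satisfy:
\begin{enumerate}[(L1),leftmargin=*]
\item If $a,b,c$ appear in this order on a line, then $D(a,c)=D(a,b)+D(b,c)$.
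\item If $a$ precedes $c$ on a line, and $a$ precedes $b$ on a different line, then $D(a,c)<D(a,b)+D(b,c)$.
\end{enumerate}
A \emph{point} is an occurrence of a vertex on a line, and the \emph{size} of the system is its number of points. The system is \emph{symmetric} if $D$ is symmetric.
\end{definition}

Taking $b=c$ in (L2) gives consistency:
\begin{equation}\label{consistent}
\text{for any $a\ne c$, there is at most one line on which $a$ precedes $c$.}
\end{equation}
In particular, two distinct vertices lie on at most two common lines. Both axioms are preserved if we delete points, lines or vertices. They are also preserved if we cut a line into consecutive parts and regard the parts as separate lines, since the parts share no vertex.

Given a linear order on $V$, a \emph{piece} is a consecutive part of a line whose vertices are increasing in that order.

\begin{lemma}\label{reduction}
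Given a weighted graph $G$ on $n$ vertices and $p$ pairs, there is a line system with $n$ vertices and at most $p$ lines whose size equals the number of edges of a distance preserver. If $G$ is undirected, the system is symmetric. If $G$ is acyclic, every line is increasing in a topological order of $G$.
\end{lemma}
\begin{proof}
In the directed case, first make the weights nonnegative by a feasible potential; this does not change which paths are shortest. Join every pair at infinite distance by a very heavy auxiliary edge, which no path for the given pairs will use. Then add $\epsilon2^{-i}$ to the weight of the $i$-th edge, for a sufficiently small $\epsilon>0$. Now all weights are positive and all shortest paths are unique. The shortest paths $\pi_1,\dots,\pi_p$ for the given pairs are also shortest in $G$, so their union $H$ is a preserver. Let $D$ be the new distance function.

Assign each edge of $H$ to one path $\pi_i$ that uses it. The $i$-th line lists, in order, the vertices at which $\pi_i$ enters its assigned edges, that is, their tails in the direction of $\pi_i$. The size is $|E(H)|$, and (L1) holds because a line is a subsequence of a shortest path.

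For (L2), let $a$ precede $c$ on line $i$, and let $a$ precede $b$ on line $j\ne i$. The shortest path from $a$ to $c$ starts with an edge assigned to $\pi_i$. The shortest path from $a$ to $b$ starts with an edge assigned to $\pi_j$. These edges differ, so the unique shortest path from $a$ to $c$ does not pass through $b$.
\end{proof}

\subsection{Counting tools and known bounds}
For nonnegative integers $t_1,\dots,t_N$ we have
\begin{equation}\label{cs}
\sum_i t_i\ \le\ N+\sqrt{N\sum_i t_i(t_i-1)}.
\end{equation}
This is the Cauchy--Schwarz inequality applied to the numbers $\max\{t_i-1,0\}$. It yields the standard count of four-cycles.

\begin{lemma}\label{c4}
If a simple bipartite graph has $h$ vertices on each side, $m$ edges and $c$ four-cycles, then $m\le 2h^{3/2}+2hc^{1/4}$.
\end{lemma}
\begin{proof}
For an ordered pair of distinct left vertices, let $t$ be its number of common neighbors. Let $S=\sum t$, over all such pairs. Since $\sum t(t-1)=4c$, inequality \eqref{cs} gives $S\le h^2+2h\sqrt c$. Also $S=\sum_v\deg(v)(\deg(v)-1)$, over the right vertices $v$. So \eqref{cs} gives $m\le h+\sqrt{hS}$, and the lemma follows.
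\end{proof}

We use a weak form of Seymour's theorem on the integrality gap of feedback arc sets.

\begin{lemma}[\cite{Sey95,ENSS98}]\label{fas}
Suppose that the arcs of a digraph carry nonnegative numbers that sum to at least $1$ on every directed cycle, and to at most $T$ in total, where $T\ge2$. Then the digraph can be made acyclic by deleting $O(T\log^2T)$ arcs.
\end{lemma}

The next bounds are needed only when $p$ is small.

\begin{lemma}[\cite{CE06,Bod21}]\label{few}
Any $p$ pairs have a distance preserver with $O(n+n^{2/3}p)$ edges in a weighted digraph, and with $O(n+n^{1/2}p)$ edges in a weighted undirected graph.
\end{lemma}

\section{Lines that follow a common order}\label{ordered}
This section treats systems whose lines break into few pieces with respect to one order. We prove the following statement.

\begin{lemma}\label{ordered-bound}
Consider a line system with at most $n$ vertices and at most $p$ lines, and a linear order on its vertices. Suppose that the lines can be cut into at most $q$ pieces in total, where $q\ge p$. Then the size $I$ of the system satisfies
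$$I=O\brac{n^{4/5}p^{1/5}q^{2/5}+n+q}.$$
\end{lemma}

By adding unused labels, assume that $n$ is a power of $2$ and that the vertices are labeled from $\{0,1,\dots,n-1\}$ in the given order. Let $k_x$ be the number of pieces of line $x$, and number these pieces along $x$. Summing over all ordered pairs of lines, equal ones included, we get
\begin{equation}\label{pairs}
\sum_{x,z}(k_x+k_z)\le 2pq.
\end{equation}

A \emph{step} is an ordered pair of consecutive vertices of a line. By \eqref{consistent}, each step belongs to one line only.

\begin{definition}
Two steps $(a,b)$ and $(a',b')$ with $a\ne a'$ and $b\ne b'$ form a \emph{swap} if $(a,b')$ and $(a',b)$ are also steps, and
$$D(a,b')+D(a',b)\le D(a,b)+D(a',b').$$
\end{definition}

\begin{claim}\label{swap}
Let $x,z$ be lines, possibly equal. Let step $(a,b)$ come before step $(u,v)$ on $x$, and let step $(a',b')$ come before step $(u',v')$ on $z$. Then $(a,b),(a',b')$ and $(u,v),(u',v')$ are not both swaps.
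\end{claim}
\begin{proof}
Suppose that they are; see Figure~\ref{double}. The successor of $a$ on $x$ is $b\ne b'$, so the step $(a,b')$ lies on a line other than $x$. By (L2) and the triangle inequality,
\begin{align*}
D(a,v)&<D(a,b')+D(b',v)\le D(a,b')+D(b',u')+D(u',v),\\
D(a',v')&\le D(a',b)+D(b,u)+D(u,v').
\end{align*}
Add these and apply the two swap inequalities. This gives
$$D(a,v)+D(a',v')<\big(D(a,b)+D(b,u)+D(u,v)\big)+\big(D(a',b')+D(b',u')+D(u',v')\big).$$
By (L1) the two sides are equal, a contradiction.
\end{proof}

We distinguish two ranges of the parameters.

\subsection*{Case 1: $p^3q\le n^3$}
Here consistency is enough. Let $x\ne z$ be lines. Suppose that a common vertex lies in the $i$-th piece of $x$ and the $j$-th piece of $z$, and give it the label $i-j$. Two common vertices with the same label would appear in the same order on both lines. Indeed, either they lie in the same two pieces, which are increasing, or both indices are larger for one of them. This contradicts \eqref{consistent}. So $x$ and $z$ have at most $k_x+k_z$ common vertices.

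Let $\deg(v)$ be the number of lines through $v$. By \eqref{pairs}, we have $\sum_v\deg(v)(\deg(v)-1)\le2pq$. Then \eqref{cs} gives $I\le n+\sqrt{2npq}$. Finally, $p^3q\le n^3$ is equivalent to $\sqrt{npq}\le n^{4/5}p^{1/5}q^{2/5}$.

\subsection*{Case 2: $p^3q>n^3$}
At least $I-q$ steps lie inside pieces. Let $J\subseteq\{0,\dots,n-1\}$ be a dyadic interval of size $2^i$, where $1\le i\le\log n$; we call $i$ its \emph{level}. Let $G_J$ be the bipartite graph of those steps inside pieces that go from the left half of $J$ to the right half. Every step inside a piece belongs to exactly one graph $G_J$. Since pieces are increasing, each piece has at most one step in each $G_J$.

\begin{claim}\label{cycles}
For each $i$, the graphs $G_J$ of level $i$ contain at most $2pq$ four-cycles in total.
\end{claim}
\begin{proof}
A four-cycle of $G_J$ has two pairs of opposite edges. A pair of largest total $D$-length is a swap, and it determines the four-cycle. So it suffices to count the swaps whose two steps lie in a common graph $G_J$ of level $i$.

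Fix lines $x,z$, and consider such swaps with the first step on $x$ and the second on $z$. If the steps lie in the $j$-th piece of $x$ and the $j'$-th piece of $z$, give the swap the label $j-j'$. Suppose that two different swaps have the same label. If they use different pieces, then both indices are larger for one of them. If they use the same two pieces, then they belong to different intervals of level $i$, and both pieces meet the left interval first. In either case the two swaps come in the same order on $x$ and on $z$, contrary to Claim~\ref{swap}.

Hence there are at most $k_x+k_z$ swaps for $x,z$, and \eqref{pairs} finishes the proof.
\end{proof}

Let $m_i$ be the total number of edges in the $n/2^i$ graphs of level $i$. Counting by pieces gives
$$m_i\le qn/2^i.$$
On the other hand, let $c_J$ be the number of four-cycles in $G_J$. By Lemma~\ref{c4}, the concavity of the fourth root, and Claim~\ref{cycles},
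$$m_i=O\Big(\sum_J\big(2^{3i/2}+2^ic_J^{1/4}\big)\Big)=O\brac{n2^{i/2}+n^{3/4}(2^ipq)^{1/4}}.$$
Let $w\ge1$. Use the first bound when $2^i>w$ and the second otherwise. All sums are geometric, so
$$I-q=O\brac{qn/w+n\sqrt w+n^{3/4}(wpq)^{1/4}}.$$
Set $w=(q^3n/p)^{1/5}$, which is at least $1$ because $q\ge p$. The first and third terms both equal $n^{4/5}p^{1/5}q^{2/5}$. The second equals $n^{11/10}p^{-1/10}q^{3/10}$, which is smaller because $p^3q>n^3$. This proves Lemma~\ref{ordered-bound}.

\section{Finding a common order}\label{finding}
We now show that every line system contains a large part to which Lemma~\ref{ordered-bound} applies.

\begin{lemma}\label{dichotomy}
Let $k\ge20$ and $g\ge7$ be integers. Consider a line system with $n$ vertices and $p$ lines, each line having exactly $kg$ points. Suppose that its size $I=pkg$ is at least $4n$, and let $r=\lfloor I/(4n)\rfloor$. By deleting points, lines and vertices, we can obtain a line system and an order on its vertices of one of the following types.
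\begin{enumerate}[(i),leftmargin=*]
\item The size is at least $I/6$, and the lines can be cut into $O(pk\log^2n)$ pieces in total.
\item There are at most $2n/g$ vertices and at most $r^2$ lines, the size is at least $r^2k/480$, and every line is increasing.
\end{enumerate}
If the system is symmetric, then we can obtain type (ii).
\end{lemma}

Divide each line into $k$ \emph{windows} of $g$ consecutive points. The \emph{length} of a window is the $D$-distance from its first point to its last, and it is positive. The \emph{scale} $R_x$ of a line $x$ is the $\lceil k/4\rceil$-th largest length of its windows. Thus at least $k/4$ windows of $x$ have length at least $R_x$, and fewer than $k/4$ have length greater than $R_x$.

Let $V'$ be the set of vertices that lie on at least $r$ lines. For $v\in V'$, let $\tau(v)$ be the $r$-th largest scale of a line through $v$. Write $\rt(u,v)=D(u,v)+D(v,u)$ for the roundtrip distance. Call two distinct vertices $u,v\in V'$ \emph{close} if
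$$\rt(u,v)\le2\min\{\tau(u),\tau(v)\}.$$

\subsection*{Case 1: every $u\in V'$ is close to fewer than $r$ vertices $v$ with $\tau(v)\ge\tau(u)$}
We obtain type (i), and show that the system is not symmetric.

\paragraph{Selecting points.} Call the point $v$ of line $x$ \emph{good} if $v\in V'$, $R_x\le\tau(v)$, and its window has length at most $R_x$. At each vertex, fewer than $r$ points fail one of the first two conditions; this accounts for at most $nr\le I/4$ points. At most $I/4$ points fail the third condition. So the number $N$ of good points is at least $I/2$.

Say that two good points \emph{conflict} if they lie in the same window and their vertices are close. Charge each close pair to an endpoint with the smaller value of $\tau$. By the assumption of this case, there are at most $nr\le I/4$ close pairs. Each lies on at most two lines, so there are at most $I/2\le N$ conflicts. By Tur\'an's theorem, there is a conflict-free set of at least $N^2/(N+2N)\ge I/6$ good points. We keep these points and delete all others.

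If $u,v$ are two kept points in the same window of a line $x$, then
\begin{equation}\label{far}
\rt(u,v)>2\min\{\tau(u),\tau(v)\}\ge2R_x.
\end{equation}
In a symmetric system this is impossible, because the window has length at most $R_x$ and so $\rt(u,v)\le2R_x$. Each window would then keep at most one point, giving $I/6\le pk=I/g$. Since $g\ge7$, the system is not symmetric.

\paragraph{Ordering the vertices.} Form a digraph on $V$ with an arc $(u,v)$ whenever $u,v$ are consecutive kept points of a window. Give this arc the number
$$\xi(u,v)=D(u,v)/\rt(u,v).$$
Consider a directed cycle of total $D$-length $\Lambda$. By the triangle inequality, each of its arcs has $\rt(u,v)\le\Lambda$. So $\xi$ sums to at least $1$ on the cycle.

The arcs from one window of $x$ have total $D$-length at most $R_x$, by (L1). By \eqref{far}, their numbers sum to less than $1$. Hence the total of $\xi$ is at most $pk$. We have $pk\le n^2$ by \eqref{consistent}, since each window contains an ordered pair of its own. By Lemma~\ref{fas}, deleting $O(pk\log^2n)$ arcs makes the digraph acyclic.

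Take a topological order of the remaining digraph. Cut the lines between windows and at the deleted arcs. This leaves $O(pk\log^2n)$ parts, all increasing.

\subsection*{Case 2: some $o\in V'$ is close to at least $r$ vertices $v$ with $\tau(v)\ge\tau(o)$}
We obtain type (ii). Let $B$ be a set of exactly $r$ such vertices, and put $\tau=\tau(o)>0$. Every $v\in B$ has $\rt(o,v)\le2\tau$.

\paragraph{Selecting lines.} For each $v\in B$, choose $r$ lines through $v$ of scale at least $\tau(v)\ge\tau$. Let $t_x$ be the number of times line $x$ is chosen, so $\sum_xt_x=r^2$. Two vertices of $B$ lie on at most two common lines. Hence $\sum_xt_x(t_x-1)\le2r^2$, and $\sum_xt_x^2\le3r^2$. By Cauchy--Schwarz, at least $r^2/3$ distinct lines are chosen. Clearly at most $r^2$ are.

On each chosen line $x$, fix a point $v_x\in B$. Call a window \emph{long} if its length is at least $\tau$. The line $x$ has at least $k/4$ long windows, and at most one of them contains $v_x$. So at least $(k/4-1)/2\ge k/10$ long windows lie entirely on one side of $v_x$. This side is the same, either after $v_x$ or before it, for at least half of the chosen lines. Keep only these lines; there are at least $r^2/6$ of them.

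\paragraph{Ordering the vertices.} Define $\phi(u)=D(o,u)$ if the common side is after $v_x$, and $\phi(u)=-D(u,o)$ if it is before. We claim that if $u$ precedes $u'$ on a kept line $x$, and both lie on the common side, then
\begin{equation}\label{monotone}
\phi(u')-\phi(u)\ge D(u,u')-2\tau.
\end{equation}
In the first case, the triangle inequality gives
$$D(o,u')\ge D(v_x,u')-D(v_x,o),\qquad D(o,u)\le D(o,v_x)+D(v_x,u).$$
In the second case, it gives
$$D(u,o)\ge D(u,v_x)-D(o,v_x),\qquad D(u',o)\le D(u',v_x)+D(v_x,o).$$
In both cases, subtracting and using (L1) yields $\phi(u')-\phi(u)\ge D(u,u')-\rt(o,v_x)$. This proves \eqref{monotone}.

On each kept line, \emph{mark} the first, fifth, ninth, and so on, of the long windows on the common side. This marks at least $k/40$ windows per line. Two marked windows of a line have at least three long windows between them. So points $u,u'$ in an earlier and a later marked window have $D(u,u')\ge3\tau$, and \eqref{monotone} gives $\phi(u)<\phi(u')$. Order the vertices by $\phi$, breaking ties arbitrarily.

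\paragraph{Selecting vertices.} Let $U$ be a uniformly random set of $\lceil n/g\rceil\le2n/g$ vertices. A given window misses $U$ with probability at most $(1-g/n)^{n/g}<1/2$. So some choice of $U$ meets at least half of all marked windows. In each marked window that meets $U$, keep one point of $U$. Delete all other points, and all vertices outside $U$.

Every remaining line is increasing, and the size is at least $\frac12\cdot\frac{r^2}{6}\cdot\frac{k}{40}=r^2k/480$. This proves Lemma~\ref{dichotomy}.

\section{Preservers for general graphs}\label{final}
Combining the last two sections gives a bound for every line system.

\begin{lemma}\label{general}
A line system with $n$ vertices and $p$ lines has size
$$I=O\brac{n^{20/21}p^{11/21}\log^{4/21}n+np^{1/3}+p}.$$
If it is symmetric, then $I=O\brac{n^{8/9}p^{5/9}+np^{1/3}+p}$.
\end{lemma}
\begin{proof}
Let $d=I/n$ be the average degree, let $\ell=I/p$ be the average number of points on a line, and put
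$$\rho=\frac{d\ell}{n}=\frac{I^2}{pn^2}.$$
Since $\ell\rho^{10}=I^{21}/(n^{20}p^{11})$ and $\ell\rho^4=I^9/(n^8p^5)$, our aim is to show that $\ell\rho^{10}=O(\log^4n)$ in general, and that $\ell\rho^4=O(1)$ for symmetric systems.

Let $K\ge20$ be a large absolute constant. We may assume that $d\ge K$, $\ell\ge K$ and $d^2\ell\ge Kn$, because otherwise $I=O(np^{1/3}+p)$. Applying \eqref{cs} to the numbers of points on the lines, and using \eqref{consistent}, we get $I\le p+n\sqrt p$. As $\ell\ge2$, this gives $\rho\le4$.

\paragraph{Parameters.} Set $k=\lceil K(1+\rho^{-4})\rceil$. Since $\rho\le4$, we have $k=O(\rho^{-4})$. If $\ell<14k$, then $\ell\rho^4=O(1)$, so also $\ell\rho^{10}=O(1)$, and we are done. Assume therefore that $\ell\ge14k$, and set $g=\lfloor\ell/(2k)\rfloor$. Then $g\ge7$ and $\ell/4\le kg\le\ell/2$.

Cut each line into new lines of exactly $kg$ points, discarding a remainder of fewer than $kg$ points. The new system has size between $I/2$ and $I$, and has at most $4p$ lines. Its size is at least $4n$, so Lemma~\ref{dichotomy} applies to it, with $r=\Theta(d)$.

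\paragraph{Type (ii) is impossible.} Suppose that we obtain type (ii). Apply Lemma~\ref{ordered-bound} with at most $r^2$ lines and at most $r^2$ pieces:
$$r^2k=O\brac{(n/g)^{4/5}r^{6/5}+n/g+r^2}.$$
Divide by $r^2k$, and use $r=\Theta(d)$ and $g=\Theta(\ell/k)$. We get
$$1\le C\brac{\frac1{(k\rho^4)^{1/5}}+\frac{n}{d^2\ell}+\frac1k},$$
where the constant $C$ does not depend on $K$. Each of the three terms is at most $K^{-1/5}$. This is a contradiction if $K$ is large enough.

A symmetric system always yields type (ii). So for such a system we must have $\ell<14k$, which proves the second bound.

\paragraph{Type (i).} Apply Lemma~\ref{ordered-bound} with at most $4p$ lines and $q=O(pk\log^2n)$ pieces:
$$I=O\brac{n^{4/5}p^{3/5}(k\log^2n)^{2/5}+n+pk\log^2n}.$$
If the second term is the largest, then $I=O(n)$ and we are done. If the first is the largest, then
$$\ell\rho^2=\frac{I^5}{n^4p^3}=O(k^2\log^4n).$$
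If the third is the largest, then $\ell=O(k\log^2n)$, which implies the same estimate because $\rho\le4$. Substituting $k=O(\rho^{-4})$ gives $\ell\rho^{10}=O(\log^4n)$.
\end{proof}

\subsection{Proof of Theorem \ref{preserver}}
Take the line system of Lemma~\ref{reduction}. Since $p\le n^2$, an additive term $p$ is dominated by each of the three claimed bounds.

For (1), apply the first bound of Lemma~\ref{general}. If $p\ge n^{1/4}$, then $np^{1/3}\le n^{20/21}p^{11/21}$, as required. If $p<n^{1/4}$, then Lemma~\ref{few} already gives $O(n)$ edges.

For (2), apply the second bound of Lemma~\ref{general}. If $p\ge n^{1/2}$, then $np^{1/3}\le n^{8/9}p^{5/9}$. If $p<n^{1/2}$, then Lemma~\ref{few} gives $O(n)$ edges.

For (3), every line is a single piece in a topological order. Apply Lemma~\ref{ordered-bound} with $q=p$. \qed

\subsection{Proof of Theorem \ref{replacement}}
We use the standard reduction to detours, as in \cite{BGPV17}. We may assume that $t$ is reachable from $s$. Let $\pi=\langle s=u_0,u_1,\dots,u_L=t\rangle$ be a simple shortest path, and let $G'=G\setminus E(\pi)$.

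Consider an edge $f_i=(u_i,u_{i+1})$ such that $t$ is reachable from $s$ in $G\setminus\{f_i\}$, and take a simple shortest path in that graph. Let $a_i$ be its last vertex on $\pi[s,u_i]$, and let $b_i$ be its first vertex after $a_i$ on $\pi[u_{i+1},t]$. The part between $a_i$ and $b_i$ has no internal vertex on $\pi$ and is not the edge $f_i$. So it lies in $G'$, and
$$\dist(s,t,G\setminus\{f_i\})\ge\wts(\pi[s,a_i])+\dist(a_i,b_i,G')+\wts(\pi[b_i,t]).$$

There are fewer than $n$ pairs $(a_i,b_i)$. By Theorem~\ref{preserver}(1), they have a distance preserver $H'\subseteq G'$ with $\tilde O(n^{31/21})=\tilde O(n^{3/2-1/42})$ edges. Let $H=H'\cup\pi$. The right-hand side above is the length of a walk from $s$ to $t$ in $H\setminus\{f_i\}$, so $H$ preserves the distance when $f_i$ fails. If the failed edge is not on $\pi$, then $\pi$ itself survives in $H$. If the failure separates $s$ from $t$ in $G$, it does so in $H$ as well. \qed

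\end{document}
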